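\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amscd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}
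\newcommand{\TS}{\overline{\mathrm{Sym}}{}}

\title[Geometric genus and degree]{Geometric genus and degree on very general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it 2020 Mathematics Subject Classification}: 14J70, 14F17, 14G17, 32Q45.\\
{\it Key words}: projective hypersurface, algebraic hyperbolicity, geometric genus, Frobenius direct image}

\begin{document}

\begin{abstract}
Using reduction to positive characteristic, we show that an $m$-dimensional subvariety $Z$ of a very general hypersurface of degree $d\ge 4n-2$ in $\PP^n$ has geometric genus at least $(d-3n)^m\deg(Z)/(m+1)!$. The leading term in $d$ is optimal. In particular, the subvarieties of given geometric genus form a bounded family, in every dimension. The same estimate holds for generically finite covers, which gives a Riemann--Hurwitz inequality for the geometric genus. For $d\ge 3n$ we obtain a similar positive lower bound for the Euler characteristic of the canonical bundle.
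\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Does the geometric genus of a subvariety of a very general hypersurface control its degree? Let $X\subseteq\PP^n$, $n\ge3$, be a very general complex hypersurface of degree $d$. For curves the answer is contained in Clemens' inequality \cite{Cl}
\begin{equation}\label{eq:clemens}
2g(C)-2\ \ge\ (d-2n+1)\deg (C)\,.
\end{equation}
This is the prototype of algebraic hyperbolicity in the sense of Demailly, which asks that $2g(C)-2\ge\varepsilon\deg(C)$ for all curves and a fixed $\varepsilon>0$. After the work of many authors, completed in \cite{CR,Ye,LZ}, this property is known to hold for $X$ exactly when $d\ge\max\{5,2n-2\}$. Kobayashi hyperbolicity of a general surface of degree $d\ge 5$ is established in the recent preprint \cite{GHX}.

Much less is known about the geometric genus $p_g(Z)$, that is, the number of independent canonical forms on a desingularization, of a subvariety $Z\subseteq X$ of higher dimension $m$. Ein \cite{Ei1,Ei2} proved that $p_g(Z)>0$ if $d\ge 2n-m$, and that $Z$ is of general type if $d>2n-m$. These ranges were enlarged by Voisin \cite{Vo} and Pacienza \cite{Pa}. Numerical lower bounds for $p_g(Z)$ were given by Xu \cite{Xu} for divisors, and by Chiantini, Lopez and Ran \cite{CLR} in any codimension. For a fixed $X$, all these bounds remain bounded as $\deg (Z)\to\infty$. Ciliberto and Zaidenberg obtained genus bounds by degenerating $X$ to a scroll, and asked whether their boundedness result for curves of given genus has an analog in higher dimensions \cite[\S 3]{CZ}.

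For $m=2$, boundedness can be deduced from algebraic hyperbolicity and the Miyaoka--Yau inequality (Remark \ref{rem:surf}). From $m=3$ on there is no such deduction. Neither hyperbolicity of the ambient variety nor any amount of positivity of the canonical $\Q$-divisor forces a threefold to carry a single canonical form (Example \ref{exa:bad}).

We answer the question in all dimensions, for $d$ in a range linear in $n$. Our main result, Theorem \ref{thm:main}, gives
\begin{equation}\label{eq:intro}
p_g(Z)\ \ge\ \frac{(d-3n)^m}{(m+1)!}\,\deg (Z)\qquad\text{if}\quad d\ge 4n-2\,,
\end{equation}
for every irreducible subvariety $Z\subseteq X$ of dimension $m\ge1$, however singular. Hence the subvarieties of given geometric genus form a bounded family (Corollary \ref{cor:bounded}). The leading term $d^m/(m+1)!$ cannot be improved, even for subvarieties of arbitrarily large degree (Example \ref{exa:cones}). We also show that a desingularization $Y$ of $Z$ satisfies
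\begin{equation}\label{eq:intro2}
\chi(Y,K_Y)\ \ge\ \frac{(d-3n+1)^m}{(m+1)!}\,\deg (Z)\qquad\text{if}\quad d\ge 3n\,.
\end{equation}
We do not reach the range $d\ge 2n$ in which \eqref{eq:clemens} is effective, and for curves \eqref{eq:clemens} remains the better estimate. However, a restriction linear in $n$ is necessary, since $X$ contains lines when $d\le 2n-3$.

Both inequalities hold for every smooth projective $Y$ with a generically finite map to $X$. For a dominant map $f:Y\to X$ and $d\ge 4n-2$ this yields a Riemann--Hurwitz inequality (Corollary \ref{cor:RH}):
\[
p_g(Y)\ \ge\ \Big(1-\frac{3n}{d}\Big)^{n-1}\deg(f)\,p_g(X)\,.
\]
Moreover, the numbers $h^{i,0}(Y)$ with $i<m$ are uniformly small compared with $p_g(Y)$ when $d$ is large (Corollary \ref{cor:hodge}). Inequalities of this kind are usually derived from differential forms on the target. Thus $\chi(K_Y)\ge0$ for varieties of maximal Albanese dimension \cite{GL}, and there is a Riemann--Hurwitz inequality for the topological Euler characteristic when the target has nef cotangent bundle \cite{AMP}. Our $X$, by contrast, is simply connected and has no symmetric differentials.

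The method is as follows. The Riemann--Roch formula expresses $\chi(K_Y)$ through the Todd class of $X$, which is explicit, and the relative Todd class of $f$. We prove that the latter becomes nonnegative after a twist by $\cO(n-1)$, independently of $d$ (Theorem \ref{thm:todd}). To this end we reduce modulo large primes and prove a vanishing theorem for the pullback to $Y$ of a Frobenius direct image on $X$ (Theorem \ref{thm:van}). Genericity of $X$ enters only through the variational method of Clemens, Ein and Voisin, recalled in \S\ref{sec:maps}. The other tools, recalled in \S\ref{ssec:facts}, are the Deligne--Illusie decomposition and the canonical filtration of a Frobenius direct image. For earlier uses of Frobenius to measure the positivity of vector bundles and of their Chern characters see \cite{Ar,HSu}. In \S\ref{sec:genus} we deduce \eqref{eq:intro} and \eqref{eq:intro2}, and \S\ref{sec:examples} contains the examples.

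\section{Maps to generic hypersurfaces}\label{sec:maps}

\subsection{Generalities}\label{ssec:general}
Let $U=H^0(\PP^n,\cO(d))$, where now $n\ge2$. We call a hypersurface $X\subseteq\PP^n_\C$ of degree $d$ \emph{generic} if it has an equation whose coefficients are algebraically independent over $\Q$. A very general hypersurface is generic, and a generic hypersurface is smooth. Up to the end of \S\ref{sec:genus} we work in the following setting:
\begin{itemize}
\item[(S1)] $X\subseteq \PP^n$ is a generic hypersurface of degree $d$;
\item[(S2)] $Y$ is a smooth, connected, projective variety of dimension $m\ge1$;
\item[(S3)] $f:Y\to X$ is a morphism, generically finite onto its image.
\end{itemize}
We put $H=f^*\cO_X(1)$ and $\delta=H^m>0$. So $H$ is nef and big, and $\delta=\deg(Z)$ when $f$ is a desingularization of $Z\subseteq X$.

Let $\cX\subseteq\PP^n\times U$ be the universal hypersurface. It is the total space of the vector bundle $M=\ker\big(U\otimes\cO_{\PP^n}\to\cO_{\PP^n}(d)\big)$. We regard $X$ as the fibre of $\cX$ over an equation as above, and put $\cT=T_\cX|_X$. The two projections give exact sequences
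\[
0\to T_X\to\cT\to U\otimes\cO_X\to0\,,\qquad
0\to M|_X\to\cT\to T_{\PP^n}|_X\to0\,.
\]
The next lemma is due to Voisin \cite{Vo}.

\begin{lem}\label{lem:voisin}
The bundle $\cT(1)$ is globally generated.
\end{lem}

\begin{proof}
The action of $\mathrm{GL}_{n+1}$ on $\cX$ gives sections of $\cT$ whose images generate $T_{\PP^n}|_X$. So it suffices to show that $M(1)$ is globally generated. For a form $G$ of degree $d-1$, the element $x_iG\otimes x_j-x_jG\otimes x_i$ of $U\otimes H^0(\cO(1))$ is a section of $M(1)$. At any point these sections span the space of forms of degree $d$ vanishing there, which is the fibre of $M$.
\end{proof}

We will also use the following condition:
\begin{itemize}
\item[(S4)] there are a reduced simple normal crossing divisor $E$ on $Y$, an effective divisor $D$ supported in $E$, and an integer $a>0$ such that $A=aH-D$ is ample.
\end{itemize}
This can always be achieved by blowing up $Y$. Indeed, by Kodaira's lemma $H\sim_\Q A_0+D_0$ with $A_0$ ample and $D_0$ effective. Take a log resolution $\mu$ of $D_0$ by blowups with smooth centers. Then $\mu^*A_0-G$ is ample for a suitable effective exceptional $\Q$-divisor $G$, and we let $D$ be a multiple of $\mu^*D_0+G$.

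Assuming (S4), we put $\Theta=T_Y(-\log E)$ and denote by $\phi:\Theta\to f^*T_X$ the differential of $f$.

\begin{lem}\label{lem:deform}
There is a commutative diagram of vector bundles on $Y$ with exact rows
\begin{equation}\label{eq:diagram}
\begin{CD}
0@>>>\Theta@>>>\Theta'@>>>U\otimes\cO_Y@>>>0\\
@. @V{\phi}VV @V{\phi'}VV @|\\
0@>>>f^*T_X@>>>f^*\cT@>>>U\otimes\cO_Y@>>>0\,.
\end{CD}
\end{equation}
\end{lem}

\begin{proof}
The coefficients of the equation of $X$ generate a polynomial $\Q$-algebra $R_0\subseteq\C$. The data $(Y,E,f)$ are defined over a finitely generated $R_0$-algebra $R_1\subseteq\C$. After inverting an element of $R_1$, we may assume that $R_1$ is smooth over $R_0$, that the model of $Y$ is smooth over $R_1$, and that the model of $E$ has relative simple normal crossings.

Then $B=\Spec(R_1\otimes_\Q\C)$ is smooth over $U=\Spec(R_0\otimes_\Q\C)$. It carries a family of pairs $(\cY,\cE)$ with a map $\cY\to\cX\times_UB$, whose fibre at the point $b$ given by $R_1\subseteq\C$ is $(Y,E,f)$. Replace $B$ by a locally closed subvariety through $b$ which is \'etale over $U$. We take $\Theta'=T_\cY(-\log\cE)|_Y$, and for $\phi'$ the differential of $\cY\to\cX$.
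\end{proof}

\subsection{Koszul complexes and reduction modulo $p$}\label{ssec:koszul}
For a map of vector bundles $\psi:\cE\to\cG$ we denote by $\Kos(\psi)=\Sym\cG\otimes\bigwedge^\bullet\cE$ its Koszul complex. It is a complex of graded $\Sym\cG$-modules, whose part of weight $k$ is
\[
\Kos_k(\psi)=\Big[\ \cdots\to\Sym^{k-2}\cG\otimes\textstyle\bigwedge^2\cE\to\Sym^{k-1}\cG\otimes\cE\to\Sym^k\cG\ \Big]\,.
\]
The term $\Sym^{k-b}\cG\otimes\bigwedge^b\cE$ is placed in cohomological degree $-b$. If $f$ is an immersion and $E=0$, then $\Kos_k(\phi)$ resolves the $k$-th symmetric power of the normal bundle of $f$.

\begin{prop}\label{prop:koszul}
Assume {\rm (S1)--(S4)}. There are an integer $l>0$, a finitely generated subring $R\subseteq\C$ smooth over $\Z$, and a model of $(X,Y,E,D,f)$ over $R$ with the following properties. The models of $X$ and $Y$ are smooth and projective, and that of $E$ has relative simple normal crossings. On the fibre over any closed point of $\Spec R$, denoted by the same letters, one has
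\begin{equation}\label{eq:kosvan}
\HH^j\big(Y,\Kos_k(\phi)\otimes\cO(K_Y+lA+sH)\big)=0\qquad\text{for all}\quad j>0,\ \ s\ge k\ge0\,.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:voisin} the bundle $\cG=f^*(\cT(1))\oplus\cO(H)$ is a quotient of some $\cO_Y^{\oplus r}$. Choose $R$ and a model with the stated smoothness properties, such that this surjection and diagram \eqref{eq:diagram} extend to $Y_R$, and $A$ is ample on $Y_R$.

The natural map $\Kos_k(\phi)\to\Kos_k(\phi')$ is a quasi-isomorphism on every fibre. Indeed, a local splitting of the upper row of \eqref{eq:diagram} induces one of the lower row, and identifies $\phi'$ with $\phi\oplus\mathrm{id}$. So locally $\Kos(\phi')=\Kos(\phi)\otimes\Kos(\mathrm{id})$, and $\Kos(\mathrm{id})$ is a free resolution of $\cO$ in any characteristic.

Now $\Sym\cG$ is a quotient of $\cO_{Y_R}[z_1,\dots,z_r]$. Hence $\Sym\cG\otimes\bigwedge^\bullet\Theta'\otimes\cO(K_{Y_R/R})$ is a coherent sheaf on $Y_R\times\mathbb A^r$, which is projective over the Noetherian ring $R[z_1,\dots,z_r]$. By Serre's theorem its twist by $lA$ has no higher cohomology for some $l>0$. For $s\ge k\ge b$, this twist has the direct summand
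\begin{multline*}
\Sym^{k-b}\big(f^*(\cT(1))\big)\otimes\cO\big((s-k+b)H\big)\otimes\textstyle\bigwedge^b\Theta'\otimes\cO(K_{Y_R/R}+lA)\\
=\Sym^{k-b}(f^*\cT)\otimes\textstyle\bigwedge^b\Theta'\otimes\cO(K_{Y_R/R}+lA+sH)\,.
\end{multline*}
This is a vector bundle on $Y_R$ without higher cohomology. By cohomology and base change, its restriction to any fibre has no higher cohomology either. These restrictions are the terms of the complex $\Kos_k(\phi')\otimes\cO(K_Y+lA+sH)$, and they sit in nonpositive degrees. This proves \eqref{eq:kosvan}.
\end{proof}

\section{Frobenius direct images and the relative Todd class}\label{sec:frobenius}

\subsection{Three facts in positive characteristic}\label{ssec:facts}
In this subsection $X$ and $Y$ are smooth varieties over a perfect field $\kappa$ of characteristic $p>0$, and $E$ is a reduced simple normal crossing divisor on $Y$. We write $F$ for the absolute Frobenius.

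\smallskip
(F1) \emph{If $\dim Y<p$ and $(Y,E)$ lifts to $W_2(\kappa)$, then $F_*\Omega^\bullet_Y(\log E)$ is isomorphic to $\bigoplus_b\Omega^b_Y(\log E)[-b]$ in the derived category of $\cO_Y$-modules.} This is the theorem of Deligne and Illusie \cite[4.2]{DI}; see also \cite[\S 10]{EV}.

\smallskip
(F2) \emph{If $0\le D'\le (p-1)E$ is an integral divisor, then the inclusion of $\Omega_Y^\bullet(\log E)$ in $\Omega_Y^\bullet(\log E)(D')$ is a quasi-isomorphism} \cite[Lemma 3.3]{Ha}.

\smallskip
For a vector bundle $\cG$, let $\TS\,\cG=\bigoplus_k\TS^k\cG$ be the quotient of $\Sym\cG$ by the ideal generated by the $p$-th powers of local sections of $\cG$, that is, by the image of $F^*\cG\to\Sym^p\cG$. It has a local basis of monomials with all exponents smaller than $p$.

\smallskip
(F3) \emph{Let $L$ be a line bundle on $X$, and let $\nabla$ be the canonical connection on $V=F^*F_*L^{-1}$. There is a filtration by subbundles $V=V_0\supseteq V_1\supseteq\cdots$, ending with zero, such that}
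\[
\nabla V_k\subseteq V_{k-1}\otimes\Omega_X\qquad\text{\emph{and}}\qquad V_k/V_{k+1}\cong L^{-1}\otimes\TS^k\Omega_X\,.
\]
\emph{Up to sign, the maps induced by $\nabla$ on the quotients are given by formal differentiation $\TS^k\Omega_X\to\TS^{k-1}\Omega_X\otimes\Omega_X$.}

\smallskip
This is the canonical filtration of \cite{KS,XSu}, given by the powers of the ideal of the diagonal. In \'etale coordinates $x_i$, and after trivializing $L$, the bundle $V$ has the basis $\epsilon^\alpha$, $0\le\alpha_i<p$, where $\epsilon_i=1\otimes x_i-x_i\otimes1$. The subbundle $V_k$ is spanned by the $\epsilon^\alpha$ with $|\alpha|\ge k$, and $\nabla\epsilon^\alpha=-\sum_i(\partial\epsilon^\alpha/\partial\epsilon_i)\otimes dx_i$.

Differentiation also defines a pairing between $\TS^kT_X$ and $\TS^k\Omega_X$. In the monomial bases it is diagonal with entries $\alpha!$, hence perfect. The transpose of $\partial/\partial\epsilon_i$ is multiplication by $\partial/\partial x_i$.

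\subsection{A vanishing theorem}
We return to the setting (S1)--(S4), and fix $l$ and $R$ as in Proposition \ref{prop:koszul}.

\begin{thm}\label{thm:van}
Let $\tau\ge n-1$ be an integer. Consider the fibre over a closed point of $\Spec R$ whose residue characteristic $p$ exceeds $m$ and all coefficients of $lD$. Put $L=\cO_X(\tau p+la)$ and $\cB=F_*L^{-1}$. Then
\[
H^j(Y,f^*\cB)=0\qquad\text{for all}\quad j<m\,.
\]
\end{thm}

\begin{proof}
\emph{Step 1: passage to de Rham cohomology.} The residue field $\kappa$ is finite. Since $R$ is smooth over $\Z$, the map $R\to\kappa$ lifts to $W_2(\kappa)$, and so does $(Y,E)$. By (F1) and (F2), the sheaf $\cO_Y$ is a direct summand of $F_*\big(\Omega_Y^\bullet(\log E)(lD)\big)$ in the derived category. Tensor with the vector bundle $f^*\cB$ and apply the projection formula. As $F^*f^*\cB=f^*V$ with $V=F^*\cB$, we find that $H^j(Y,f^*\cB)$ is a direct summand of $\HH^j(Y,\mathcal D)$, where
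\[
\mathcal D=f^*V\otimes\Omega_Y^\bullet(\log E)(lD)
\]
is the de Rham complex of the pullback of the canonical connection. It suffices to prove that $\HH^j(Y,\mathcal D)=0$ for $j<m$.

\smallskip
\emph{Step 2: the graded pieces.} Put $V_k=V$ for $k<0$. By (F3), the subsheaves $f^*V_{k-b}\otimes\Omega_Y^b(\log E)(lD)$, for $b=0,\dots,m$, form a subcomplex of $\mathcal D$. As $k$ varies, these subcomplexes form a finite filtration. Its $k$-th quotient $\mathcal D_k$ has the terms
\[
\mathcal D_k^b=\TS^{k-b}(f^*\Omega_X)\otimes\Omega^b_Y(\log E)\otimes f^*L^{-1}(lD)
\]
and the $\cO_Y$-linear differential $\pm\sum_i(\partial/\partial\epsilon_i)\otimes(f^*dx_i\wedge\,\cdot\,)$. Since $m\le\dim X=n-1$, the complex $\mathcal D_k$ is zero unless
\begin{equation}\label{eq:range}
0\le k\le(n-1)(p-1)+m\le\tau p\,.
\end{equation}

By the last paragraph of \S\ref{ssec:facts}, the Serre dual of $\mathcal D_k$ is $\mathcal C_k\otimes\cM$, where
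\[
\cM=\cO(K_Y)\otimes f^*L(-lD)=\cO(K_Y+lA+\tau pH)
\]
and $\mathcal C_k$ is the part of weight $k$ of the complex
\[
\mathcal C=\Kos(\phi)\otimes_{\Sym f^*T_X}\TS\, f^*T_X\,.
\]
So it suffices to prove that $\HH^j(Y,\mathcal C_k\otimes\cM)=0$ for all $j>0$ and all $k$ in the range \eqref{eq:range}.

\smallskip
\emph{Step 3: removing the truncation.} The $p$-th powers of a local basis of $f^*T_X$ form a regular sequence in $\Sym f^*T_X$. Hence the module $\TS\,f^*T_X$ has a finite resolution whose $i$-th term is
\[
\Sym f^*T_X\otimes\cE_i\,,\qquad\text{where}\quad\cE_i=f^*F^*\textstyle\bigwedge^iT_X
\]
has weight $ip$. The terms of $\Kos(\phi)$ are locally free over $\Sym f^*T_X$. Therefore $\mathcal C_k$ is quasi-isomorphic to the total complex of
\[
\cdots\to\Kos_{k-2p}(\phi)\otimes\cE_2\to\Kos_{k-p}(\phi)\otimes\cE_1\to\Kos_k(\phi)\,.
\]
Thus it suffices to prove that, for $\cK=\Kos_u(\phi)\otimes\cM$ with $0\le u\le\tau p$, one has
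\begin{equation}\label{eq:goal}
\HH^j\big(Y,\cK\otimes\cE_i(sH)\big)=0\qquad\text{for all}\quad j>i\ge0,\ \ s\ge0\,.
\end{equation}
(Only $s=0$ is needed; the other values serve for the induction.)

\smallskip
\emph{Step 4: proof of \eqref{eq:goal}.} For $i=0$ this is \eqref{eq:kosvan}, because $\tau p+s\ge u$. Put $\cE_i'=f^*F^*\big(\bigwedge^iT_{\PP^n}|_X\big)$. The Euler sequence and the normal sequence of $X$ give exact sequences
\begin{gather*}
0\to\cE'_{i-1}\to\cO(ipH)^{\oplus\binom{n+1}{i}}\to\cE'_i\to0\,,\\
0\to\cE_i\to\cE_i'\to\cE_{i-1}(dpH)\to0\,.
\end{gather*}
From the first one we get, by induction on $i$, that $\HH^j(\cK\otimes\cE_i'(sH))=0$ for all $j>0$ and $s\ge0$. The second one then shows that, for $j>0$, the space $\HH^j(\cK\otimes\cE_i(sH))$ is a quotient of $\HH^{j-1}\big(\cK\otimes\cE_{i-1}((s+dp)H)\big)$. Another induction on $i$ gives \eqref{eq:goal}.
\end{proof}

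\subsection{Positivity of the relative Todd class}
We go back to characteristic zero. If $\xi_i$ are the Chern roots of $T_X$, then $\td(\Omega_X)=\prod_i\xi_i/(e^{\xi_i}-1)$, and similarly for $Y$. The Riemann--Roch formula reads
\begin{equation}\label{eq:RR}
\chi\big(Y,\cO(K_Y)\otimes\cG\big)=\int_Y\td(\Omega_Y)\ch(\cG)\,.
\end{equation}
We consider the \emph{relative Todd class}
\[
\Phi_f=\td(\Omega_Y)\cdot f^*\td(\Omega_X)^{-1}\,.
\]

\begin{thm}\label{thm:todd}
Assume {\rm (S1)--(S3)}. Then for every integer $\tau\ge n-1$ one has
\[
\int_Y\Phi_f\,e^{\tau H}H^j\ \ge\ 0\qquad\text{for}\quad j=0,\dots,m\,.
\]
\end{thm}

\begin{proof}
First let $j=0$. The class $f^*\td(\Omega_X)^{-1}e^{\tau H}$ is a polynomial in $H$. So by \eqref{eq:RR} the integral is determined by the polynomial $\chi(K_Y+tH)$. The latter does not change under blowups with smooth centers. Hence we may assume (S4).

Take a closed point of $\Spec R$ and the bundle $\cB$ as in Theorem \ref{thm:van}. By that theorem and Serre duality,
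\begin{equation}\label{eq:chi}
\int_Y\td(\Omega_Y)\,f^*\ch(\cB^\vee)=\chi\big(Y,\cO(K_Y)\otimes f^*\cB^\vee\big)=h^m(Y,f^*\cB)\ge0\,.
\end{equation}
By (F3), the bundle $F^*\cB^\vee$ has a filtration with quotients $L\otimes\TS^kT_X$. So
\[
\ch(F^*\cB^\vee)=e^{c_1(L)}\prod_{i=1}^{n-1}\frac{e^{p\xi_i}-1}{e^{\xi_i}-1}\,.
\]
Since $\ch_k(F^*\cB^\vee)=p^k\ch_k(\cB^\vee)$, we get, with $h=c_1(\cO_X(1))$,
\[
p^{1-n}\ch(\cB^\vee)=e^{(\tau+la/p)h}\prod_{i=1}^{n-1}\frac{e^{\xi_i}-1}{p\,(e^{\xi_i/p}-1)}\,.
\]
The right hand side is a polynomial in $h$ and the Chern classes of $X$. As $p\to\infty$, its coefficients tend to those of $e^{\tau h}\td(\Omega_X)^{-1}$. The intersection numbers of $H$, the $c_i(Y)$ and the $f^*c_i(X)$ are the same on all fibres over $\Spec R$, and there are closed points of arbitrarily large characteristic. Dividing \eqref{eq:chi} by $p^{n-1}$ and passing to the limit, we obtain the case $j=0$.

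We continue by induction on $j$. For $j=m$ the integral equals $\delta$, so let $0<j<m$. Choose a general hyperplane defined over $\Q$, and let $X_1\subseteq\PP^{n-1}$ be its intersection with $X$. Since such hyperplanes are Zariski dense, we may assume by Bertini's theorems that $Y_1=f^{-1}(X_1)$ is a smooth connected divisor. A linear change of coordinates over $\Q$ preserves algebraic independence of the coefficients, so $X_1$ is generic. Also $H^{m-1}\cdot Y_1=\delta>0$. Thus $f_1:Y_1\to X_1$ satisfies (S1)--(S3).

The normal bundle of $Y_1$ in $Y$ is the pullback of that of $X_1$ in $X$. Hence $\Phi_{f_1}=\Phi_f|_{Y_1}$, and
\[
\int_Y\Phi_f\,e^{\tau H}H^j=\int_{Y_1}\Phi_{f_1}\,e^{\tau H}H^{j-1}\ge0\,.\qedhere
\]
\end{proof}

\section{Bounding geometric genera of subvarieties}\label{sec:genus}

\subsection{The adjoint Hilbert polynomial}
Define polynomials $Q_j$ by
\[
\Big(\frac{x}{e^x-1}\Big)^{n+1}e^{zx}=\sum_{j\ge0}Q_j(z)\,x^j\,.
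\]
Then $Q_j'=Q_{j-1}$. The substitution $w=e^x-1$ gives
\[
Q_n(z)=\operatorname*{Res}_{x=0}\frac{e^{zx}\,dx}{(e^x-1)^{n+1}}=\operatorname*{Res}_{w=0}\frac{(1+w)^{z-1}dw}{w^{n+1}}=\frac{(z-1)(z-2)\cdots(z-n)}{n!}\,.
\]

\begin{lem}\label{lem:Q}
For $1\le j\le n$ the following hold:
\begin{itemize}
\item[(i)] $Q_j(n+1-z)=(-1)^jQ_j(z)$, and $Q_j$ is nonnegative, strictly increasing and convex on $[n,\infty)$;
\item[(ii)] if $j\ge2$ and $v\ge0$, then
\[
Q_j(2n+v)-Q_j(2n)\ \ge\ \frac{v^{j-1}}{j!}\Big(v+\frac{j(3n-1)}{2}\Big)\,;
\]
\item[(iii)] if $z\ge n+2j-2$, then $2Q_j(z+2)-Q_j(z+3)\ge Q_j(z)$.
\end{itemize}
\end{lem}

\begin{proof}
The symmetry is clear for $j=n$, and follows in general by differentiation. By Rolle's theorem,
\[
Q_j(z)=\frac1{j!}\prod_{i=1}^j(z-r_i)\qquad\text{with}\quad r_1>\dots>r_j\quad\text{and}\quad r_i\le n+1-i\,.
\]
This gives the rest of (i). By symmetry $\sum r_i=j(n+1)/2$. So $j!\,Q_j(2n+v)$ is a monic polynomial in $v$ with positive coefficients, and the coefficient of $v^{j-1}$ is $j(3n-1)/2$. This gives (ii).

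For (iii) put $y_i=z+2-r_i$, so that $y_i\ge2j-1+i\ge2$. Then
\[
1\le w:=\frac{Q_j(z+3)}{Q_j(z+2)}=\prod_{i=1}^j\Big(1+\frac1{y_i}\Big)\le\prod_{i=1}^j\frac{2j+i}{2j-1+i}=\frac32\,.
\]
Hence $w^2(2-w)-1=(w-1)(1+w-w^2)\ge0$. Since $(1+1/y_i)^{-2}\ge1-2/y_i\ge0$, we conclude that
\[
2-w\ \ge\ w^{-2}\ \ge\ \prod_{i=1}^j\Big(1-\frac2{y_i}\Big)=\frac{Q_j(z)}{Q_j(z+2)}\,.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:hilbert}
Assume {\rm (S1)--(S3)}, and let $P(t)=\chi(Y,K_Y+tH)$. Then
\[
P(t)=\sum_{j=0}^m\gamma_j\,\pi_j(t)\qquad\text{with all}\quad\gamma_j\ge0\quad\text{and}\quad\gamma_m=\delta\,,
\]
where
\begin{equation}\label{eq:pi}
\pi_j(t)=\frac1d\Big(Q_{j+1}(d-n+1+t)+(-1)^jQ_{j+1}(2n-t)\Big)\,.
\end{equation}
\end{prop}

\begin{proof}
Put $\gamma_j=\int_Y\Phi_f\,e^{(n-1)H}H^j$. Then $\gamma_m=\delta$, and $\gamma_j\ge0$ by Theorem \ref{thm:todd}. By \eqref{eq:RR}, the Euler sequence and the normal sequence,
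\[
P(t)=\int_Y\Phi_f\,e^{(n-1)H}\cdot\Big(\frac H{e^H-1}\Big)^{n+1}\,\frac{e^{dH}-1}{dH}\,e^{(t-n+1)H}\,.
\]
The coefficient of $H^j$ in the product of the last three factors is
\begin{equation}\label{eq:pi2}
\frac1d\Big(Q_{j+1}(d+t-n+1)-Q_{j+1}(t-n+1)\Big)\,.
\end{equation}
As $j+1\le m+1\le n$, this equals \eqref{eq:pi} by Lemma \ref{lem:Q}(i).
\end{proof}

To pass from Euler characteristics to Hodge numbers we use the difference operator $\Delta P(t)=P(t+1)-P(t)$.

\begin{lem}\label{lem:KV}
In the same setting,
\[
p_g(Y)\ge2P(1)-P(2)\qquad\text{and}\qquad h^{i,0}(Y)\le\Delta^{m-i}P(1)\quad\text{for}\quad 0\le i\le m\,.
\]
\end{lem}

\begin{proof}
Let $Y_k$ be the intersection of $k$ general members of $|H|$. It is smooth, and $H$ is nef and big on it. By adjunction and the Kawamata--Viehweg vanishing theorem,
\[
h^0(K_{Y_k})\le h^0(K_{Y_k}+H)=\chi(K_{Y_k}+H)=\Delta^kP(1)\,.
\]
The adjunction sequence of $Y_1$ now gives
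\[
p_g(Y)\ge h^0(K_Y+H)-h^0(K_{Y_1})\ge P(1)-\Delta P(1)=2P(1)-P(2)\,.
\]
Also $H^i(Y_k,\cO(-H))=0$ for $i<m-k$. So $H^i(\cO_Y)$ injects into $H^i(\cO_{Y_{m-i}})$, which has dimension $h^0(K_{Y_{m-i}})$.
\end{proof}

\subsection{The main inequalities}

\begin{thm}\label{thm:main}
Let $X\subseteq\PP^n$ be a very general hypersurface of degree $d$. Let $Y$ be a smooth, connected, projective variety of dimension $m\ge1$, and let $f:Y\to X$ be a morphism which is generically finite onto its image. Put $\delta=(f^*\cO_X(1))^m$.
\begin{itemize}
\item[(i)] If $d\ge3n$, then
\[
\chi(Y,K_Y)\ \ge\ \frac{(d-3n+1)^m}{(m+1)!}\,\delta\,.
\]
\item[(ii)] If $d\ge\max\{3n,\,2n+2m\}$, in particular if $d\ge4n-2$, then
\[
p_g(Y)\ \ge\ \frac{(d-3n)^m}{(m+1)!}\,\delta\,.
\]
\end{itemize}
\end{thm}

\begin{proof}
We use Proposition \ref{prop:hilbert}.

(i) Put $v=d-3n+1>0$. By \eqref{eq:pi} and Lemma \ref{lem:Q}(i), for $0\le j\le m$ one has
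\[
d\,\pi_j(0)\ \ge\ Q_{j+1}(2n+v)-Q_{j+1}(2n)\ \ge\ 0\,.
\]
Hence $P(0)\ge\delta\,\pi_m(0)$. Since $v+(m+1)(3n-1)/2\ge v+3n-1=d$, Lemma \ref{lem:Q}(ii) gives $\pi_m(0)\ge v^m/(m+1)!$.

(ii) For $m=1$ this follows from (i), since then $p_g(Y)=\chi(K_Y)+1$. Let $m\ge2$, and put now $v=d-3n\ge0$. Fix $j\le m$ and write $Q=Q_{j+1}$. By \eqref{eq:pi},
\begin{multline*}
d\,\big(2\pi_j(1)-\pi_j(2)\big)=\big[\,2Q(d-n+2)-Q(d-n+3)\,\big]\\
+(-1)^j\big[\,2Q(2n-1)-Q(2n-2)\,\big]\,.
\end{multline*}
We have $d-n\ge n+2m\ge n+2(j+1)-2$. So by Lemma \ref{lem:Q}(iii) the first bracket is at least $Q(d-n)=Q(2n+v)$. The second bracket lies between $0$ and $Q(2n)$, because $Q$ is nonnegative, increasing and convex on $[n,\infty)$, and $2n-2\ge n$. Thus
\begin{equation}\label{eq:pos}
d\,\big(2\pi_j(1)-\pi_j(2)\big)\ \ge\ Q_{j+1}(2n+v)-Q_{j+1}(2n)\ \ge\ 0\,.
\end{equation}
By Lemma \ref{lem:KV}, \eqref{eq:pos} and Lemma \ref{lem:Q}(ii),
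\[
p_g(Y)\ \ge\ \sum_{j=0}^m\gamma_j\big(2\pi_j(1)-\pi_j(2)\big)\ \ge\ \frac{\delta\,v^m}{d\,(m+1)!}\Big(v+\frac{(m+1)(3n-1)}2\Big)\,.
\]
As $m\ge2$, the last factor is at least $v+3n=d$.
\end{proof}

\subsection{Boundedness, covers and holomorphic forms}
In this subsection $n\ge3$, and $X\subseteq\PP^n$ is a very general hypersurface of degree $d\ge4n-2$. In particular $d>3n$.

\begin{cor}\label{cor:bounded}
An irreducible subvariety $Z\subseteq X$ of dimension $m\ge1$ and geometric genus at most $\rho$ satisfies
\[
\deg (Z)\ \le\ \frac{(m+1)!\,\rho}{(d-3n)^m}\,.
\]
Hence for every $\rho$ these subvarieties form a bounded family.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main}(ii) to a desingularization of $Z$. Subvarieties of bounded degree are parametrized by finitely many components of the Chow variety.
\end{proof}

\begin{cor}\label{cor:RH}
If $f:Y\to X$ is a surjective, generically finite morphism from a smooth, connected, projective variety, then
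\[
p_g(Y)\ \ge\ \Big(1-\frac{3n}d\Big)^{n-1}\deg(f)\,p_g(X)\,.
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main}(ii) with $m=n-1$ and $\delta=d\deg(f)$, and note that $p_g(X)=\binom{d-1}n\le d^n/n!$.
\end{proof}

\begin{cor}\label{cor:hodge}
There is a constant $C_n$, depending only on $n$, such that every $Y$ as in Theorem \ref{thm:main} satisfies
\[
h^{i,0}(Y)\ \le\ C_n\,d^{\,i-m}\,p_g(Y)\qquad\text{for}\quad 0\le i\le m\,.
\]
\end{cor}

\begin{proof}
By \eqref{eq:pi2}, $\pi_j$ is a polynomial in $(d,t)$ of total degree $j$, with coefficients depending only on $n$ and $j$. The coefficient of $d^j$ is $1/(j+1)!$. Hence, as $d\to\infty$,
\[
2\pi_j(1)-\pi_j(2)=\frac{d^j}{(j+1)!}+O(d^{j-1})\qquad\text{and}\qquad\Delta^k\pi_j(1)=O(d^{j-k})\,.
\]
Moreover, $2\pi_j(1)-\pi_j(2)>0$ for all $d\ge4n-2$ and $j\le n-1$, by \eqref{eq:pos} and Lemma \ref{lem:Q}(i). So there is $C_n$ such that $\Delta^k\pi_j(1)\le C_n\,d^{-k}\big(2\pi_j(1)-\pi_j(2)\big)$ for all $j,k\le n-1$ and all these $d$. Take $k=m-i$, multiply by $\gamma_j\ge0$, sum over $j$, and apply Lemma \ref{lem:KV}.
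\end{proof}

\section{Examples and low degrees}\label{sec:examples}

\begin{exa}\label{exa:cones} \emph{Sections by cones.}
The leading term in Theorem \ref{thm:main} is optimal, even for arbitrarily large $\delta$. Let $X$ be generic and $1\le m\le n-1$. Choose general forms $g_1,\dots,g_n$ of degree $k$ on $\PP^m$ with rational coefficients. Map the total space of $\cO_{\PP^m}(k)$ to $\PP^n$ by
\[
(y,s)\longmapsto\big(s:g_1(y):\dots:g_n(y)\big)\,,
\]
and let $Y$ be the preimage of $X$. Since this map is defined over $\Q$ and $X$ is generic, $Y$ is smooth by Bertini's theorem.

As $(1:0:\dots:0)\notin X$, the projection $Y\to\PP^m$ is finite of degree $d$, and the direct image of $\cO_Y$ is $\bigoplus_{i=0}^{d-1}\cO(-ik)$. So $Y$ is connected, $\delta=dk^m$, and
\[
p_g(Y)=\sum_{i=1}^{d-1}\binom{ik-1}m\ \le\ \frac{k^m}{m!}\sum_{i=1}^{d-1}i^m\ <\ \frac{d^m}{(m+1)!}\,\delta\,.
\]
If $m\le n-2$, the forms $g_i$ map $\PP^m$ birationally onto its image. Then $Y$ is a desingularization of the intersection of $X$ with the cone over this image.
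\end{exa}

\begin{exa}\label{exa:bad} \emph{Threefolds without canonical forms.}
(i) Let $S$ be a fake projective plane, that is, a compact ball quotient surface with $p_g(S)=q(S)=0$. The fourfold $S\times S$ is Kobayashi hyperbolic. For any irreducible curve $C\subseteq S$, the divisor $S\times C$ has geometric genus $0$. These divisors do not form a bounded family. So Corollary \ref{cor:bounded} is not a consequence of hyperbolicity.

(ii) Let $C$ be a hyperelliptic curve of genus $g\ge 2$. Let $Y$ be a desingularization of the quotient of $C^3$ by the diagonal action of the hyperelliptic involution, and let $H$ be the pullback of $\cO(1,1,1)$ from $(\PP^1)^3$. The singular points of the quotient are terminal, of type $\frac12(1,1,1)$. So $K_Y-(g-1)H$ is $\Q$-linearly equivalent to an effective divisor, where $H$ is big and base point free and $g$ is arbitrarily large. Nevertheless, counting invariant forms gives $p_g(Y)=0$ and $\chi(K_Y)=-3g^2-1$.
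\end{exa}

\begin{rem}\label{rem:surf}
For surfaces, boundedness holds in the whole range $d\ge\max\{5,2n-2\}$, by a standard argument. In this range all curves on a very general $X$ satisfy $2g(C)-2\ge\varepsilon\deg (C)$ for some $\varepsilon>0$ \cite{LZ}. Hence every surface $Z\subseteq X$ is of general type \cite[Proposition 3.2]{Se}. Its minimal model $Y$ maps to $X$ by a morphism, since $X$ contains no rational curve. A general curve in $|5K_Y|$ gives $30K_Y^2\ge5\varepsilon\,K_Y\cdot H$. By the Hodge index theorem and the Miyaoka--Yau inequality,
\[
\deg (Z)\le\frac{(K_Y\cdot H)^2}{K_Y^2}\le\frac{36K_Y^2}{\varepsilon^2}\le\frac{324\,(1+p_g(Z))}{\varepsilon^2}\,.
\]
This covers the divisors on very general threefolds of degree $d\ge6$ in $\PP^4$, the case singled out in \cite[\S3]{CZ}.
\end{rem}

For subvarieties of dimension at least three, a gap remains between the range of Theorem \ref{thm:main} and the range where $X$ contains lines.

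\begin{quest}
\emph{Let $X\subseteq\PP^n$, $n\ge4$, be a very general hypersurface of degree $d\ge2n-2$. Is there always $\varepsilon>0$ such that $p_g(Z)\ge\varepsilon\deg (Z)$ for all irreducible subvarieties $Z\subseteq X$?}
\end{quest}

\end{document}
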